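\documentclass[a4paper]{article}
\usepackage[margin=22truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\LG}{\mathbf{L}\Gamma}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fsl}{\mathfrak{sl}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
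\newtheorem{remark}[theorem]{Remark}

\title{\bfseries Exotic Associators and the Kernel of the Johnson Homomorphism\\ in Higher Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For every sufficiently large genus $g$, the Johnson homomorphism on the Malcev Lie algebra of the Torelli group is shown to have a kernel in degree $16g-3$. It is also shown that the mapping class group has no Zariski dense orbit on the genus $g$ Gonzalez--Drinfeld associators lying over a given Drinfeld associator. Both results come from graph homology classes attached to the queer Lie superalgebra $\mathfrak{psq}(3)$.
\end{abstract}

\noindent\textit{MSC2020: 57K20 (primary); 17B10, 17B56, 18G85, 20F36, 20F40.}

\section{Introduction}

A Drinfeld associator \cite{drinfeld} identifies completed braids in the plane with chord diagrams, in a way that respects the doubling of strands. Enriquez \cite{elliptic} carried this notion over to the torus, and Gonzalez \cite{gonzalez} to a closed surface $\Sigma$ of any genus $g$. Taniguchi \cite{taniguchi} has proved that these \textit{Gonzalez--Drinfeld associators} exist, by lifting the KZB connection of \cite{enriquez} to framed configurations. The next problem is to classify them. The mapping class group $\Gamma_{g,1}$ of $\Sigma$ relative to a disk acts on the associators with a fixed accompanying Drinfeld associator, and the simplest possible answer would be that they form a torsor under Hain's relative completion of $\Gamma_{g,1}$. For $g=1$, the transitivity is essentially a conjecture of Enriquez \cite{elliptic}.

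Infinitesimally, this is a question on the Johnson homomorphism. Let $H=H_1(\Sigma)$, and let $\mathfrak{h}_g$ be the Lie algebra of derivations of positive degree of the free Lie algebra $\mathbb{L}(H)$ which kill the symplectic element. Let $\gr\mathcal{I}_{g,1}$ be the rational graded Lie algebra of the lower central series of the Torelli group. The Johnson homomorphism is the natural map
\[
	\tau_g\colon \gr\mathcal{I}_{g,1}\to\mathfrak{h}_g ,
\]
and its image $\mathfrak{m}_g$ is generated by the degree-$1$ part $\Lambda^3H$. The kernel contains a central line in degree $2$, and the quotient by this line is the graded nilradical of the relative completion \cite{hain}. Hain calls the determination of the remaining kernel one of the fundamental problems of the subject, and its vanishing, at least stably, heads his list of optimistic statements \cite[Section 1]{survey}.

In the stable range, the simplest answer is the correct one. Kupers--Randal-Williams \cite{krw} showed that the stable kernel consists of trivial representations. Felder--Naef--Willwacher \cite{fnw} showed that the higher genus Grothendieck--Teichm\"uller Lie algebra of \cite{felder} agrees with the relative completion in degrees $W\leq g/3$, and Naef--Willwacher \cite{nw} deduced the injectivity of the Johnson homomorphism in that range. We prove that both halves of the simplest answer fail once the genus is fixed.

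\begin{theorem*}[Theorem \ref{thm:johnson}]
For all sufficiently large $g$, the kernel of $\tau_g$ in degree $16g-3$ contains a copy of $H$. The same holds for the closed surface. In particular, the relative completion of the mapping class group does not act faithfully on the Malcev completion of the fundamental group.
\end{theorem*}

\begin{theorem*}[Theorem \ref{thm:assoc}]
For all sufficiently large $g$ and any genus $g$ Gonzalez--Drinfeld associator $Z$, for instance a KZB associator, there is another one with the same accompanying Drinfeld associator which is not in the Zariski closure of the orbit $Z\cdot\Gamma_{g,1}$. The two differ by the exponential of a derivation of degree $16g$.
\end{theorem*}

\noindent Our proof does not give an explicit lower bound for $g$, and we do not claim that these degrees are the smallest possible.

We work with the Chevalley--Eilenberg complex of a variant of the graph Lie algebra of \cite{fnw}. Its unstable part splits into sectors $r=1,2,\dotsc$, and the $r$-th sector is governed by Lie superalgebras of dimension $(r|r)$ with an odd invariant form. After a truncation, it contributes to generators and relations only in weights close to $2gr$, and only through semistable superalgebras. The first of these is $\mathfrak{psq}(3)$, for which $r=8$.

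Several ingredients come from earlier work. Graph cocycles defined by Batalin--Vilkovisky integrals go back to Kontsevich \cite{kontsevich}; see \cite{hl}. Queer superalgebras were used in that formalism by Barannikov \cite{barannikov} and by Alekseev--Naef--Pulmann--\v{S}evera \cite{anps}. Our derived invariants play the role of the modified traces of \cite{gkp}. The sectors come from the homology of Littlewood complexes, computed by Sam--Snowden--Weyman \cite{ssw}, and the weight estimates for local cohomology follow the method of Teleman \cite{teleman}.\\

\noindent\textbf{Organisation of the paper.} Section \ref{sec:graph} sets up the graph complex and its truncations, and Section \ref{sec:super} rewrites it in terms of supergroup invariants. The two cycles are constructed in Section \ref{sec:main} and shown not to be boundaries in Section \ref{sec:survival}. The theorems are deduced in Section \ref{sec:result}. Appendix \ref{sec:proj} proves a projectivity criterion.

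\section{The Graph Complex}\label{sec:graph}

We work over $\CC$, which does not affect the statements on $\tau_g$. We write $\Sp=\Sp(H)$, $V_\mu$ for its irreducible representations, $\ell(\lambda)$ for the number of rows of a partition, and $O(1)$ for a quantity bounded independently of $g$.

\begin{definition}
Let $I$ be a finite set.
\begin{itemize}
	\item A \textit{vertex} is a pair $(B,\gamma)$ of a finite set and a \textit{genus} $\gamma\geq0$ whose \textit{weight} $|B|+2\gamma-2$ is positive. The space $F(I)$ has as a basis the commutative monomials in vertices whose sets $B$, possibly empty, partition $I$. The \textit{splitting} $s_{ij}\colon F(I)\to F(I\sqcup\{i,j\})$ is the derivation with
	\[
		s_{ij}(B,\gamma)=(B\sqcup\{i,j\},\gamma-1)+\sum_{B=B'\sqcup B'',\ \gamma=\gamma'+\gamma''}(B'\sqcup\{i\},\gamma')\,(B''\sqcup\{j\},\gamma''),
	\]
	where terms containing a non-vertex are omitted. Splittings commute with each other. A \textit{submodule} of $F$ is a collection of subspaces stable under bijections and splittings.
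	\item The space $E(I)$ is spanned by the partitions of $I$ into pairs, called \textit{edges}, and singletons decorated linearly by $H$, called \textit{hairs}. Edges and hairs are odd. The differential $\Delta$ is the sum of all the ways of joining two hairs into an edge by the symplectic form.
	\item For a submodule $M$, we put $\sC(M)=\bigoplus_m (M(m)\otimes E(m))_{\mathrm{S}_m}$. Its differential is $d=d_\mathrm{split}+\Delta$, where $d_\mathrm{split}$ applies $\frac12s_{ij}$ and adds the edge $\{i,j\}$.
\end{itemize}
\end{definition}

A graph of total weight $W$ with $e$ edges and $h$ hairs has the \textit{degree} $k=W-e$ and the \textit{defect} $\delta=3W-|I|$. The defect is a sum of non-negative contributions of the vertices, and only the \textit{cubic} vertices ($|B|=3$, $\gamma=0$) contribute zero. Since $|I|=2e+h$, we have
\begin{align}\label{eq:count}
	W+2k=h+\delta,\qquad 3k=h-e+\delta.
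\end{align}
The complex $\sC(F)$ is the Chevalley--Eilenberg coalgebra of the dg Lie algebra $\mathfrak{G}_g$ of connected graphs, placed in homological degree $k-1$, whose bracket joins two hairs. The following is the analogue of results in \cite{fnw,nw}.

\begin{lemma}\label{lem:connected}
We have $H_i(\mathfrak{G}_g)=0$ for $i>0$. The projection to trees of genus zero embeds $H_0(\mathfrak{G}_g)$ into $\mathfrak{h}_g$ as a Lie algebra, bijectively in weight $1$.
\end{lemma}
\noindent Proof. Filter by the total genus $\gamma$, which $\Delta$ raises. With $h$ labelled hairs, the splitting complex computes the weight zero part of $H^e_c(\mathcal{M}_{\gamma,h})$ \cite{cgp}, and $W=2\gamma-2+h$. By Poincar\'e duality and Harer's formula for the virtual cohomological dimension \cite{harer}, this vanishes for $e<W$ if $\gamma>0$, and for $e<W-1$ if $\gamma=0$. What remains for $\gamma=0$ is the Lie algebra of trivalent trees modulo IHX, which is $\mathfrak{h}_g$ \cite{kontsevich}. In weight $1$, the two graphs of genus $1$ cancel each other.\qed

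\begin{lemma}\label{lem:kostant}
The homology of $(E,\Delta)$ is the sum of irreducible $\Sp\times\mathrm{S}_{|\lambda|}$-modules $V_\mu\otimes S^\lambda$, one for each $\mu$ with $\ell(\mu)\leq g$ and each finite set $J$ of positive integers. If $m_1\geq m_2\geq\cdots$ are the column lengths of $\mu$, this summand has
\[
	e=\sum_{j\in J}j,\qquad h=|\mu|+2\sum_{j\in J}(g-m_j)\geq g|J|,\qquad \ell(\lambda)\geq\max J.
\]
For $\mu=\varnothing$ and $|J|=r$, the summands are indexed by the partitions $\alpha$ with $\ell(\alpha)\leq r$. They have $h=2gr$, and $\lambda$ consists of the rows $2g+r+1+\alpha_i$ $(1\leq i\leq r)$ followed by the transpose of $\alpha$.
\end{lemma}
\noindent Proof. This is a form of the main result of \cite{ssw} for the symplectic group. Evaluated on $\CC^N$, the functor $E$ is the cochain complex of the Siegel nilradical of $\mathfrak{sp}_{2N}$ with coefficients in $\Lambda(\CC^N\otimes H)$. By skew Howe duality, the multiplicity space of $V_\mu$ there is the simple $\mathfrak{sp}_{2N}$-module whose $\rho$-shifted highest weight has the entries $a_j=g-m_j+j$. Kostant's theorem \cite{kostant} gives one summand for each set $J$ of sign changes, in degree $\sum_Jj$, and $(g+i-\lambda_i)_i$ is the increasing rearrangement of the $\pm a_j$. The formulae follow.\qed\\

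We denote by $N_r$ the sum of the summands with $\mu=\varnothing$ and $|J|=r$. The filtration of $\sC(M)$ by $|I|$ has the first page $\bigoplus_m(M(m)\otimes H(E(m)))_{\mathrm{S}_m}$, with the differential $d_\mathrm{split}$. Its $\Sp$-invariant part is the direct sum of the \textit{sectors}
\[
	\sK_r(M)=\bigoplus_m(M(m)\otimes N_r(m))_{\mathrm{S}_m}.
\]

\begin{definition}
Let $F_N\subset F$ be the sum of the isotypic components of type $\lambda$ and defect $\delta$ with $\ell(\lambda)+\delta\leq N$.
\end{definition}

A splitting adds two boxes to $\lambda$ and lowers $\delta$ by two, so $F_N$ is a submodule. The coproduct $F(I\sqcup I')\to F(I)\otimes F(I')$ replaces $\lambda$ by subdiagrams and distributes the defect, so $\sC(F_N)$ is a subcoalgebra of $\sC(F)$.

\begin{lemma}\label{lem:cluster}
For each $c\geq0$, there is $D$ with the following property for large $g$. If $V_\mu$ occurs in $H_k(\sC(F_{2g+c}))$ with $k\leq1$ in a weight $2\leq W\leq16g$, then $|\mu|,|k|\leq D$, and $2gr-2k\leq W\leq 2gr+D$ for some $r\geq1$.
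\end{lemma}
\noindent Proof. Take a pair $(\mu,J)$ contributing to the first page and put $r=|J|$. We have $r\geq1$ since $e>0$, and $r\leq16$ since $gr\leq h\leq W+2k$. With $\varsigma=\sum_{j\notin J}m_j$, the equation \eqref{eq:count} gives
\[
	3\geq 3k\geq h-e=\varsigma+\sum_{j\in J}(2g-m_j-j).
\]
A term with $j\leq48$ is at least $g-48$. If $j>48$, at least $32$ smaller indices lie outside $J$. Then $m_j\leq\varsigma/32$, and the term is at least $-c-\varsigma/32$. For large $g$, the first case is therefore impossible, and $\varsigma$, $|\mu|$, $k$ and all the $2g-j$ are $O(1)$. Hence $m_j=0$ for $j\in J$, $h\geq2gr$ and $e=2gr+O(1)$.\qed\\

Non-trivial representations are detected by adding legs.

\begin{definition}
For $n\geq0$, we define $F^{[n]}(I)$ like $F(I\sqcup\{1,\dotsc,n\})$, but also allow the pairs $(\{l,i\},0)$ of weight zero, where $l\in\{1,\dotsc,n\}$ is a \textit{leg} and $i\in I$. The splitting is given by the same formula. For a submodule $M\subset F$, the submodule $M^{[n]}$ consists of the elements whose part outside these pairs lies in $M$. We keep the definitions of $k$ and of $\delta=3W-|I|\geq-n$, so that \eqref{eq:count} still holds, and define $F^{[n]}_N$ by $\ell(\lambda)+\delta\leq N$.
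\end{definition}

Adding or removing $n$ elements changes $\ell(\lambda)$ and $\delta$ by at most $n$, so we have
\begin{align}\label{eq:interleave}
	(F_N)^{[n]}\subset F^{[n]}_{N+2n}\subset (F_{N+4n})^{[n]}.
\end{align}

\begin{lemma}\label{lem:legs}
For $g\geq n$, there is a natural isomorphism $H(\sC(M^{[n]}))\cong H(\sC(M))\otimes H^{\langle n\rangle}$, where $H^{\langle n\rangle}\subset H^{\otimes n}$ is the space of traceless tensors.
\end{lemma}
\noindent Proof. Consider the subcomplex of graphs in which some leg is connected to a vertex of positive weight. Filter it by the number of hairs and the number of edges between vertices of positive weight. The remaining differential moves a leg from its vertex to the end of a new edge. It is a tensor product of cones of identity maps, so the subcomplex is acyclic. The quotient is $\sC(M)\otimes E(n)$, and $H(E(n))=H^{\langle n\rangle}$ by Lemma \ref{lem:kostant}.\qed\\

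Given $n$ and $W$, we denote by $\sA$ the weight-$W$ part of $\sC(F^{[n]})^\Sp$, and by $\sA_{p,q}$ its subcomplex defined by the types $\lambda$ with $\lambda_p\geq q$.

\section{Graphs as Supergroup Invariants}\label{sec:super}

\subsection{Derived Invariants}

An algebraic supergroup $Q$ is \textit{quasireductive} if its even part $Q_0$ is reductive. Its projective modules coincide with the injective ones, form a tensor ideal, and stay projective on quasireductive subgroups \cite[Section 2]{ss}. We write $\fq=\fq_0\oplus\fq_1$ for the Lie superalgebra, and form $\Sym^j\fq_1$ and $\det\fq_1$ from the underlying vector space.

\begin{definition}
For a complex $M$ of $Q$-modules with homological degrees bounded below, we put $\LG_Q(M)=(M\otimes P_\bullet)^Q$, where $P_\bullet$ is a projective resolution of the trivial module.
\end{definition}

This functor preserves quasi-isomorphisms and has the following properties.
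\begin{enumerate}[(D1)]
	\item The natural map $\LG_Q(M)\to M^Q$ is a quasi-isomorphism if the terms of $M$ are projective.
	\item For quasireductive $Q\subset G$, there is a restriction $\LG_G(M)\to\LG_Q(M)$ covering $M^G\subset M^Q$. It induces $\LG_G(\Ind_Q^GV)\simeq\LG_Q(V)$, where $\Ind$ denotes the sections over the affine supervariety $G/Q$.
	\item $\LG_Q(M)$ is the total complex of a double complex with the columns $(M\otimes\Sym^j\fq_1\otimes\det\fq_1)^{Q_0}$, $j\geq0$.
\end{enumerate}
Indeed, (D2) is Frobenius reciprocity. For (D3), take the Koszul resolution $P_j=U(\fq)\otimes_{U(\fq_0)}\Sym^j\fq_1$, and use that the invariants of $U(\fq)\otimes_{U(\fq_0)}V$ are identified with $(\det\fq_1\otimes V)^{Q_0}$ by their leading terms.

\subsection{Potentials}

Let $U=U_0\oplus U_1$ have dimension $(p|q)$, with bases $u_i$ of $U_0$ and $\theta_i$ of $U_1$. Put $G=\GL(U)$, with the Lie superalgebra $\mathfrak{g}$; the character $\det\mathfrak{g}_1$ is trivial. Evaluating our collections as Schur functors, we obtain a complex of $G$-modules
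\[
	X(U)=F^{[n]}(U)\otimes E(U^*)^\Sp .
\]
The edges are the coordinates on the superspace $B$ of odd elements $b\in\Sym^2U$. Such a $b$ defines an odd bracket $\{\,,\}$ and an odd Laplacian $\Delta_b$ on functions on $U$. The vertices are the coefficients of a \textit{potential} $S$. This is a function on $U$ depending on a parameter $\hbar$ for the genus and on a square-zero parameter $\eta_l$ for each leg, and we keep the part which is multilinear in the legs. The differential $d_\mathrm{split}$ is the vector field
\[
	S\mapsto\tfrac12\{S,S\}+\hbar\Delta_bS.
\]
We use the same word, such as $u_1\theta_2\theta_3$, for a monomial of $S$ and for its coefficient.

Let $\tilde G=G\times\mathbb{G}_m$, where $\mathbb{G}_m$ acts by the weight. \textit{Invariants of $\tilde G$ and of its subgroups, derived or not, are always taken after twisting by the character of weight $-W$.} We give an element of the $j$-th column in (D3) the degree $k=(\delta+h-W)/2+j$, in accordance with \eqref{eq:count}.

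The Schur functor $S_\lambda(U)$ vanishes if and only if $\lambda_{p+1}>q$, and the non-zero ones are simple and pairwise distinct \cite{br}. Those with $\lambda_p\geq q$ are typical, hence projective \cite{kac2}. If $X_{p,q}(U)$ denotes the subcomplex defined by $\lambda_p\geq q$, we therefore have
\begin{align}\label{eq:schur}
	X(U)^{\tilde G}=\sA/\sA_{p+1,q+1},\qquad \LG_{\tilde G}(X_{p,q}(U))\simeq\sA_{p,q}/\sA_{p+1,q+1}.
\end{align}

Let $R$ be the algebra generated by the edges and the cubic vertices without legs. Graded by $(\delta+h)/2$, the complex $X(U)$ consists of finitely generated free $R$-modules. A $\CC$-point of $R$ is a triple
\[
	b\in U_0\otimes U_1,\qquad \pi\in U_0^*\otimes\Lambda^2U_1^*,\qquad f\in\Sym^3U_0^*,
\]
and $b\circ\pi$ is a skew bracket on $\mathfrak{l}:=U_1$. Modulo odd coordinates, the coefficients of $\{\pi,\pi\}$, $\{\pi,f\}$ and $\Delta_b\pi$ are the boundaries of the vertices of defect $2$. The homology of $X(U)$ is thus supported on their zero locus, which we call the \textit{Jacobi locus}. For invertible $b$, it consists of the unimodular Lie brackets on $\mathfrak{l}$ together with an invariant $f\in\Sym^3\mathfrak{l}$.

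\begin{lemma}\label{lem:line}
Let $U=\CC^{r|r}$ and $\mathcal{O}^\circ=\mathcal{O}(B)[1/\det b]$.
\begin{enumerate}[(1)]
	\item The homology of $E(U^*)^\Sp[1/\det b]$ is $\mathcal{L}:=N_r(U^*)[1/\det b]$. As a $G_0$-equivariant $\mathcal{O}^\circ$-module, it is $\mathcal{O}^\circ\otimes(\det U_0)^{-2g}$.
	\item The map $N_r(U^*)\to\mathcal{L}$ is injective. For a fixed finite-dimensional $G_0$-submodule $V\subset\mathcal{O}^\circ$ and large $g$, its image contains $(\det b)^{2g}V\otimes(\det U_0)^{-2g}$.
\end{enumerate}
\end{lemma}
\noindent Proof. (1) At $b=\sum_iu_i\theta_i$, the operator $\Delta$ pairs each of the $2gr$ odd variables in $H\otimes U_0^*$ with one even variable in $H\otimes U_1^*$. It is a polynomial de Rham differential after the odd Fourier transform, so its homology is the line $\Lambda^\mathrm{top}(H\otimes U_0^*)$. Filtering by the odd edges gives the claim.

\noindent (2) Grade by the number of factors $U_0^*$ minus the number of factors $U_1^*$. The top degree of $E(U^*)$ is $r(2g+r+1)$. The top part is freely generated over $\mathcal{O}(U_0\otimes U_1)$ by the product of $\Lambda^\mathrm{top}(H\otimes U_0^*)$ and all the edges $u_i^*u_j^*$, so it injects into $\mathcal{L}$. Every simple summand of $N_r(U^*)$ meets the top part, which proves the injectivity.

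By the factorisation of hook Schur functions \cite{br} and the Cauchy formula, we have the $G_0$-isomorphisms
\begin{align*}
	N_r(U^*)&\cong\Lambda(U_0^*\otimes U_1^*)\otimes(\det U_0)^{-2g-1}\otimes\mathcal{O}(U_0\otimes U_1),\\
	\mathcal{L}&\cong\Lambda(\Sym^2U_0^*\oplus\Lambda^2U_1^*)\otimes(\det U_0)^{-2g}\otimes\mathcal{O}(U_0\otimes U_1)[1/\det b].
\end{align*}
On the stabiliser $\GL_r$ of an invertible $b$, the two finite-dimensional factors have the same character
\[
	\prod_ix_i^{2g}(1+x_i^2)\prod_{i<j}\frac{(1+x_ix_j)^2}{x_ix_j}.
\]
Hence the right-hand sides become isomorphic once $\det b$ is inverted in the first one. The $G_0$-types in the statement only involve the Cauchy components with all $\alpha_i=2g+O(1)$, and these are polynomial. So these types have the same finite multiplicity in $N_r(U^*)$ and in $\mathcal{L}$.\qed

\section{The Main Construction}\label{sec:main}

In this section $U=\CC^{r|r}$ with $1\leq r\leq 8$, and the numbers $n$, $k$ and $W-2gr$ are fixed while $g$ grows.

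Let $M\subset F^{[n]}_{2g+c}$ be a submodule. A set $J$ contributing to the first page of $\sC(M)^\Sp$ in degree $k$ or $k\pm1$ satisfies $|J|\leq r$, $\max J\leq2g+O(1)$ and $\sum_J(2g-j)\leq O(1)$ by \eqref{eq:count}. Then $W=2g|J|+O(1)$, so $|J|=r$. For large $g$, we obtain
\begin{align}\label{eq:sector}
	H_k(\sC(M)^\Sp)=H_k(\sK_r(M))\quad\mbox{in weight }W.
\end{align}
Since $N_r(U^*)$ is projective, $\sK_r(F^{[n]})$ is resolved by the columns
\[
	\mathsf{D}_j=(F^{[n]}(U)\otimes N_r(U^*)\otimes\Sym^j\mathfrak{g}_1)^{\tilde G_0},
\]
and the rows are exact separately for each $\alpha$. We call elements \textit{bounded} if they only involve partitions $\alpha$ with all $\alpha_i=2g+O(1)$. In $\sK_r$, this means lying in $\sK_r(F^{[n]}_{2g+O(1)})$, because $\delta$ is fixed, $|\alpha|=2gr+O(1)$ and $\ell(\lambda)=\alpha_1+r$. In $\mathsf{D}_j$, by Lemma \ref{lem:line}, it means lying in
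\begin{align}\label{eq:bounded}
	\big(F^{[n]}(U)\otimes(\det b)^{2g}V\otimes(\det U_0)^{-2g}\otimes\Sym^j\mathfrak{g}_1\big)^{\tilde G_0}
\end{align}
for a finite-dimensional $V\subset\mathcal{O}^\circ$ independent of $g$.

\begin{definition}
Let $\mathcal{J}_m$ be the space of functions $(\det b)^{2m}a(\pi,f)$, where $a$ is an $\SL(U_0)\times\SL(U_1)$-invariant of bidegree $(mr,mr)$. It has the $G_0$-character $(\det U_0)^{2m}$ and the weight $2mr$. We put $\mathcal{J}=\bigoplus_m\mathcal{J}_m$.
\end{definition}

\begin{lemma}\label{lem:semistable}
If an element of $\mathcal{J}_m$ with $m>0$ is non-zero at a point of the Jacobi locus, then $r=8$, $\mathfrak{l}\cong\fsl_3$ and $f\neq0$.
\end{lemma}
\noindent Proof. We use $b$ to identify $U_0^*$ with $\mathfrak{l}$. Since semisimplicity is an open condition, we may replace $(\pi,f)$ by a point of the closed orbit in its $\SL(\mathfrak{l})$-orbit closure. Its stabiliser is reductive by Matsushima's theorem, and $\ad\mathfrak{l}$ is an ideal of the Lie algebra of the stabiliser. Hence the adjoint representation is semisimple, and $\mathfrak{l}=\mathfrak{s}\oplus\mathfrak{z}$ with $\mathfrak{s}$ semisimple and $\mathfrak{z}$ central. We have $\mathfrak{s}\neq0$ since $\pi\neq0$.

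Suppose $\mathfrak{l}\not\cong\fsl_3$. Then $\mathfrak{s}=\fsl_2^{\oplus p}$, and $f=\sum_{i=1}^pz_iC_i+f'$ with $z_i\in\mathfrak{z}$, the quadratic Casimirs $C_i$, and $f'\in\Sym^3\mathfrak{z}$. In an adapted basis, take a monomial of $a$ which is non-zero at $(\pi,f)$, and let $t$ be the number of its factors coming from $\sum_iz_iC_i$. Every index occurs in it $2m$ more times as an upper index than as a lower one. The span of the $z_i$ gives $t\leq2mp$, while $\mathfrak{s}$ gives $2t-mr=6mp$. This is a contradiction.\qed

\begin{theorem}\label{thm:vanish}
Let $r\leq7$. For each $c$, there is $c'\geq c$ such that
\[
	H_k(\sC(F^{[n]}_{2g+c})^\Sp)\to H_k(\sC(F^{[n]}_{2g+c'})^\Sp)
\]
is zero in weight $W$ for all large $g$.
\end{theorem}
\noindent Proof. We first show that bounded $d$-cycles in $\mathsf{D}_j$ of a given degree are boundaries of bounded elements. For a given defect, the sum of the spaces \eqref{eq:bounded} over all $g$ is a finitely generated module over the finitely generated algebra $\mathcal{J}$, by Hilbert's theorem. So is its submodule of cycles. By Lemma \ref{lem:semistable} and the Nullstellensatz, each homogeneous generator $a_i$ of $\mathcal{J}$ has a power $a_i^N=d(t_i)$, where $t_i\in F(U)\otimes\mathcal{O}^\circ$ can be taken semi-invariant under $\tilde G_0$. For large $g$, every cycle in \eqref{eq:bounded} has the form $\sum_ia_i^Nx_i$ with cycles $x_i$ of the same module. It is then the boundary of $\sum_it_ix_i$, which lies in \eqref{eq:bounded} for a larger space $V'$ depending only on $V$ and the $t_i$.

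Now lift a bounded cycle of $\sK_r$ to a cycle of the total complex of the $\mathsf{D}_j$. Each step of the lifting changes $\alpha$ by one box, and there are $O(1)$ steps because $\delta\geq-n$. Starting from the largest $j$, we remove its components by the previous paragraph. Thus the cycle is the boundary of a bounded element, with a bound independent of $g$ and of the cycle. We conclude by \eqref{eq:sector}.\qed\\

Now let $r=8$ and $U_0=U_1=\fsl_3$. Let $\xi$ be the point where $b$ is dual to the trace pairing and
\[
	S(u,\theta)=\tr(u^3)+\tr(u[\theta,\theta]).
\]
Up to scaling $f$, it describes the simple Lie superalgebra $\mathfrak{psq}(3)$ with its odd invariant form. The derivations of $\mathfrak{psq}(3)$ form $\mathfrak{pq}(3)$ \cite{kac1}. The only outer one is the odd map $D=\mathrm{id}\colon U_0\to U_1$, whose Hamiltonian is $C=\tr(u^2)$.

Let $Q\subset\tilde G$ be the stabiliser of $\xi$. Its identity component is $PQ(3)$, with $\fq_1=\fsl_3\oplus\CC D$. Put $\zeta=e^{2\pi\sqrt{-1}/8}$ and
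\[
	\sigma=\big(u\mapsto\zeta u^\mathsf{T},\ \theta\mapsto\zeta^{-1}\theta^\mathsf{T};\ \zeta^{-3}\big)\in Q_0.
\]
An element of $Q_0$ acts on $\mathfrak{l}$ by a multiple of an automorphism, and the scalar elements of $Q_0$ are the powers of $\sigma^2$. Hence $Q_0$ is generated by $\mathrm{PSL}_3$ and $\sigma$.

\begin{theorem}\label{thm:cycle}
Let $(n,k,W)$ be $(1,2,16g-3)$ or $(2,1,16g)$. There is $c$ such that, for large $g$, there is a cycle $x\in\sA_{8,8}\cap\sC(F^{[n]}_{2g+c})$ of degree $k$ whose class has a non-zero image under
\[
	\sA_{8,8}\to\sA_{8,8}/\sA_{9,9}\simeq\LG_{\tilde G}(X_{8,8}(U))\to\LG_Q(X(U)|_\xi).
\]
\end{theorem}
\noindent Proof. Put $Y=F^{[n]}(U)\otimes\mathcal{O}^\circ$, so that $X(U)|_\xi\simeq Y|_\xi\otimes\mathcal{L}|_\xi$. In both cases $W+2k=16g+n$, which corresponds to $\delta=n$.

\noindent\textbf{Step 1:} We show that $Y|_\xi$ is exact for $\delta<n$ and has one-dimensional homology for $\delta=n$. Filter it by the number of vertices. The vertices without legs have positive defect. The vertices carrying a given non-empty set of legs form a complex which starts with the dual of
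\[
	U^*\xrightarrow{\{S,\,\}}\Sym^2U^*\xrightarrow{(\{S,\,\},\,\Delta_b)}\Sym^3U^*\oplus\CC.
\]
The first cohomology here is the centre of $\mathfrak{psq}(3)$, which is zero, and the second one is spanned by $C$. For one leg, these sit at $\delta=-1,1$; for two legs on the same vertex, at $\delta=2,4$. So the first page vanishes for $\delta<n$ and is a line for $\delta=n$. This line survives, since the evaluation at the potential $S+\sum_l\eta_lC$ is a cocycle.

\noindent\textbf{Step 2:} Let $V$ be the tensor product of this line with $\mathcal{L}|_\xi$. By Step 1, $H_k\LG_Q(X(U)|_\xi)$ is the lowest homology of $\LG_Q(V)$. We show that it is non-zero by computing the action of $\sigma$.
\begin{itemize}
	\item On $\mathcal{L}|_\xi=(\det U_0)^{-2g}$, it acts by $(-1)^{-2g}=1$.
	\item Each leg lies on a vertex of weight $1$ which is dual to $C$, and contributes $\zeta^2\zeta^{-3}=\zeta^{-1}$.
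	\item It multiplies $D$ by $\zeta^{-2}$. The inner odd derivation with the component $[A,\,\cdot\,]\colon U_1\to U_0$ is transformed by $A\mapsto-\zeta^2A^\mathsf{T}$, which has the determinant $-1$. So $\det\fq_1$ contributes $-\zeta^{-2}=\zeta^2$.
	\item The twist contributes $\zeta^{3W}$.
\end{itemize}
The product is $\zeta^{3W+2-n}$, and $3W+2-n\equiv0\pmod 8$ in both cases. Thus the column $j=0$ in (D3) is a line. The column $j=1$ vanishes, because the $\mathrm{PSL}_3$-invariants of $\fq_1$ are spanned by $D$, which $\sigma$ does not fix.

\noindent\textbf{Step 3:} We lift this class to a bounded cycle. The group $\mathrm{PSL}_3$ is irreducible on $U_0$ and on $U_1$, so it lies in no proper parabolic subgroup of $\SL(U_0)\times\SL(U_1)$. By Kempf's theorem \cite{kempf}, neither $\pi$ nor $f$ is in the nullcone. Hence some $\Psi\in\mathcal{J}_m$ with $m>0$ is non-zero at $\xi$. By Lemma \ref{lem:semistable}, the Jacobi locus in $\{\Psi\neq0\}$ is exactly the orbit of $\xi$.

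All the fibres of $Y[1/\Psi]$ are therefore exact for $\delta<n$, so this complex is split exact in that range. Its cycles of defect $n$, tensored with $\mathcal{L}$, then surject onto $\Ind_Q^{\tilde G}V$, and the same holds for the $\tilde G_0$-invariants. The finite-dimensional space $(\Ind_Q^{\tilde G}V)^{\tilde G_0}$ surjects onto the homology in Step 2, by (D2) and (D3). By Lemma \ref{lem:line} (1), the multiplication by $\Psi$ identifies these spaces for $g$ and $g+m$. In each residue class of $g$ modulo $m$, choose finitely many invariant cycles spanning this space for one value of $g$, and multiply them by powers of $\Psi$. For large $g$ they are bounded cycles of $\mathsf{D}_0$, and one of them has a non-zero image in the homology in Step 2. It defines a cycle of $\sK_8(M)$, where $M$ is the part of some $F^{[n]}_{2g+c}$ with $\lambda_8\geq8$.

Finally, let $E'\subset E^\Sp$ consist of everything with $h>16g$ and the cycles with $h=16g$. The kernel of $E'\to N_8$ has homology only for $h\geq18g$, which does not occur in our degrees. So the cycle lifts to a cycle $x$ of $\bigoplus_m(M(m)\otimes E'(m))_{\mathrm{S}_m}\subset\sC(M)^\Sp$. The maps $E^\Sp\leftarrow E'\to N_8$ induce the identification $X(U)|_\xi\simeq Y|_\xi\otimes\mathcal{L}|_\xi$, so $x$ has the required image.\qed

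\section{Survival of the Cycles}\label{sec:survival}

The cycle $x$ could still be the boundary of a graph with a large defect. We will extend the map in Theorem \ref{thm:cycle} to $\sA_{4,4}$ and show that the rest of $\sA$ does not interfere. Throughout this section, $n\leq2$, $16g-3\leq W\leq16g$, and $g$ is large.

\begin{definition}
Choose a rational number $\tau$, and a rational number $\nu(a)$ for each basis vector $a$ of $U$. The \textit{cost} of a monomial is the sum of the following costs of its factors.
\begin{itemize}
	\item A vertex $a_1\cdots a_m$ of genus $\gamma$ with $l$ legs costs $\sum_i\nu(a_i)+l+2\gamma-2+\tau(m+l+2\gamma-2)$.
	\item An edge $a_1^*a_2^*$ costs $1-\nu(a_1)-\nu(a_2)$, and a hair in $H\otimes a^*$ costs $1-\nu(a)$.
	\item An element $a_1\otimes a_2^*$ of $\mathfrak{g}_1$ costs $1+\nu(a_1)-\nu(a_2)$.
\end{itemize}
\end{definition}

The cost is $(\delta+h)/2+j$ plus the weight for the rational cocharacter $(\nu-\frac12,\tau-\frac12)$ of $\tilde G_0$. Hence an invariant of degree $k$ costs $k+\tau W$. The cocharacter fixes any point of $R$ whose non-zero coordinates cost $0$.

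For $\dim U_1=3$, let $\Phi\in R$ be the determinant of the Killing form of the bracket $b\circ\pi$.

\begin{lemma}\label{lem:strata}
Let $k\leq3$.
\begin{enumerate}[(1)]
	\item For $U=\CC^{p+1|p}$ with $p\leq2$, we have $H_k\LG_{\tilde G}(X(U))=0$.
	\item For $U=\CC^{3|3}$, the map $H_k\LG_{\tilde G}(X(U))\to H_k\LG_{\tilde G}(X(U)[1/\Phi])$ is injective.
\end{enumerate}
\end{lemma}
\noindent Proof. Regard $X(U)\otimes\Sym^j\mathfrak{g}_1$ as a complex of sheaves on the space of pairs $(b,\pi)$. We stratify this space in (1), and its subset $\{\Phi=0\}$ in (2). By (D3), it suffices to show that the local cohomology along each stratum has no $\tilde G_0$-invariants of degree $\leq3$. Strata on which $\Delta_b\pi\neq0$ contribute nothing.

First stratify by the rank $\rho$ of $b$, and take $b=\sum_{i\leq\rho}u_i\theta_i$. For $\rho=2$, we have $\dim U_0=3$, and we subdivide by the linear form $\pi(\,\cdot\,,\theta_1,\theta_2)$. If it is non-zero on $u_1$ or $u_2$, then $\Delta_b\pi\neq0$. Otherwise, it is zero, or we can take it to be dual to $u_3$. For $\rho=3$, the unimodular brackets with $\Phi=0$ form three orbits. This leaves the seven strata in the table. We put $\nu(\theta_i)=1-\nu(u_i)$ for $i\leq\rho$, and $\nu=1$ on all the other basis vectors.
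\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|c|c|l}
	&\rho&\mbox{base point of }\pi&(\nu(u_i))_{i\leq\rho}&\tau&\mbox{bound up to }O(1)\\\hline
	\mathrm{(a)}&0&\mbox{no condition}&-&-1&k-W\geq0\\
	\mathrm{(b)}&1&\mbox{no condition}&\frac23&0&k\geq2g/3\\
	\mathrm{(c)}&2&\pi(\,\cdot\,,\theta_1,\theta_2)=0&\frac23,\frac23&0&k\geq4g/3\\
	\mathrm{(d)}&2&u_3\theta_1\theta_2&\frac12,\frac12&0&k\geq2g\\
	\mathrm{(e)}&3&0&\frac23,\frac23,\frac23&0&k\geq2g\\
	\mathrm{(f)}&3&u_3\theta_1\theta_2&\frac38,\frac38,\frac58&\frac18&8k+W\geq26g\\
	\mathrm{(g)}&3&(u_1\theta_1-u_2\theta_2)\theta_3&\frac25,\frac25,\frac15&\frac15&5k+W\geq20g
\end{array}
\]
Each bound contradicts $k\leq3$, so it remains to prove them.

A stratum is an affine bundle over a homogeneous space $\tilde G_0/K$, and the chosen cocharacter lies in $K$. Filter the local cohomology by the order of poles. The invariants of the graded pieces are the $K$-cohomology of the complex on the fibre, tensored with negative powers of the normal coordinates. The codimension and the unipotent radical of $K$ change degrees and costs only by $O(1)$. We filter further by the odd edges, whose total cost is $O(1)$.

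As in Lemma \ref{lem:line}, the homology of the hairs is $\Lambda^\mathrm{top}(H\otimes\langle u_1^*,\dotsc,u_\rho^*\rangle)$ times hairs of cost $0$. It costs $2g\sum_{i\leq\rho}(1-\nu(u_i))$, which gives the last column provided that everything else costs at least $-O(1)$. The elements of $\mathfrak{g}_1$ cost at least $0$. The normal coordinates of $b$ cost $-1$, so their inverses are harmless. There are at most two vertices with legs, and only finitely many odd vertices of negative cost, each occurring at most once. Vertices of positive genus cost at least $0$. So only the even vertices of genus $0$ without legs matter.
\begin{itemize}
	\item In (a) and (b), none of them has a negative cost.
	\item In (c) and (e), those of negative cost are the $u_i\theta_j\theta_l$ with $j,l\leq\rho$. They are exactly the normal coordinates of $\pi$.
	\item In (d), those of negative cost are the normal coordinates $u_1\theta_1\theta_2$ and $u_2\theta_1\theta_2$, and the cubics in $u_1,u_2$. The map $\{u_3\theta_1\theta_2,\,\cdot\,\}$ is injective on these cubics.
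	\item In (f) and (g), all the coordinates of $\pi$ cost at most $0$, so the normal ones are harmless. A vertex of type $u^m\theta\theta$ with $m\geq2$ costs at least $(m-2)/2$ in (f) and $2(m-2)/5$ in (g). Among the functions of type $u^m$, the kernel of $\{\pi,\,\cdot\,\}$ is spanned by the $u_3^m$ $(m\geq3)$ in (f) and by the $(u_1u_2)^m$ $(m\geq2)$ in (g). These cost $3(m-3)/4$ and $6(m-2)/5$, respectively.
\end{itemize}
In (d), (f) and (g), we are left with finitely many vertices $t$ of type $u^m$ which vanish on the kernel just described. For each of them, there is a linear combination $y$ of vertices of type $u^m\theta$ such that $dy-t$ involves none of these vertices of valence $\geq m$. Dividing by the pairs $(y,dy)$ is a quasi-isomorphism which eliminates them. This completes the proof.\qed\\

The open stratum $\mathfrak{l}\cong\fsl_2$ needs a different argument, for which we add one even variable.

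\begin{lemma}\label{lem:sl2}
Let $U=\CC^{4|3}$. If $k\leq3$ and $W-k$ is even, then $H_k\LG_{\tilde G}(X(U)[1/\Phi])=0$.
\end{lemma}
\noindent Proof. Write $U=U'\oplus\CC z$ with $U'=\CC^{3|3}$. Let $\xi'=(b_0,\pi,0)$ be a point defined on $U'$ with $b_0$ invertible and $\mathfrak{l}=\fsl_2$. Let $C$ be the quadratic Casimir and $\Theta=\theta_1\theta_2\theta_3$. The cohomology of $\{\pi,\,\cdot\,\}$ on the functions on $U'$ is $H^*(\fsl_2,\Sym\fsl_2)$, with the basis $C^i$, $\Theta C^i$ $(i\geq0)$. The stabiliser $Q'$ of $\xi'$ is quasireductive. It contains the scaling of $z$, and $\fq'_1$ is spanned by the four Hamiltonian vector fields of $C$ and the $\theta_i\theta_j$.

\noindent\textbf{Step 1:} We reduce to a slice. Each homology module of $X(U)[1/\Phi]$ is finitely generated over $R[1/\Phi]$. The points of its support are conjugate to $(b_0,\pi,f)$ with $f\in\langle zC,z^3\rangle$, and scaling $z$ shows that the orbit of $\xi'$ is the only closed one. So the $\tilde G_0$-isotypic components are finite-dimensional, and the filtration by powers of the ideal of this orbit is finite on each of them by Krull's theorem. Its graded pieces are induced from $Q'$.

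Take the following $Q_0'$-stable transversal slice at $\xi'$: we let $b=b_0+\varepsilon z^2$ with $\varepsilon$ odd, and let the cubic part of $S-\pi$ run over a complement of $\{\pi,\Sym^2U'^*\}+z\{\pi,U'^*\}$. Let $X'$ be the restriction of $X(U)$ to the slice, completed at $\xi'$. A formal section of $\tilde G\to\tilde G/Q'$ identifies the completion of $X(U)$ with the tensor product of $X'$ and the formal functions on the orbit. Hence the fibres of the graded pieces have the same $Q'_0$-weights as $H(X')$. By (D2) and (D3), it suffices to show that
\[
	H(X')\otimes\Sym\fq'_1\otimes\det\fq'_1
\]
has no $Q_0'$-invariants of degree $k$.

\noindent\textbf{Step 2:} Write $d=d_0+\varepsilon d_1$ on $X'$, and let $\sF$ be the factor generated by the vertices. The $d_0$-homology of the hairs is $\Lambda^\mathrm{top}(H\otimes U_0'^*)$ times $\Lambda(H\otimes z^*)^\Sp=\langle1,\omega,\dotsc,\omega^g\rangle$. The operator $d_1$ sends $\omega^i$ to a non-zero multiple of $\omega^{i-1}$ for $1\leq i\leq g$. On $\sF$, it is the derivation $T$ given, up to a constant, by $S\mapsto(\partial_zS)^2+\hbar\partial_z^2S$. On the invariants of the scaling of $z$, it therefore induces
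\[
	\bigoplus_{i=0}^gH(\sF)_{2i}\,\omega^i\to\bigoplus_{i=0}^g\varepsilon H(\sF)_{2i+2}\,\omega^i,
\]
where the index is the number of letters $z$. The kernel is $\ker(T^{g+1})\subset H(\sF)_0$, and the cokernel is a quotient of $\varepsilon H(\sF)_{2g+2}\,\omega^g$. We have to exclude both.

\noindent\textbf{Step 3:} We compute $H(\sF)$ in the relevant range. Let $\mathsf{m}$ run over the monomials in $z,\hbar,\eta_l$. Let $t_{\mathsf{m},i}$ and $t'_{\mathsf{m},i}$ be the coefficients of $\mathsf{m}C^i$ and $\mathsf{m}\Theta C^i$, whenever these are vertices, and put $v=t_{1,2}$ and $w=t_{z,1}$. Filter $\sF$ by the degree in the generators other than $v$, and by the total genus. The associated graded is the symmetric algebra over $\CC[v]$ of the complex dual to $\{\pi+vC^2,\,\cdot\,\}$.

Up to non-zero constants, with the Euler element $\mathsf{e}=\sum_iu_i\theta_i$, we have
\[
	\{C^2,\Theta C^i\}=C^{i+1}\pi=\{\pi,C^{i+1}\mathsf{e}\},\qquad\{C^2,C^{i+1}\mathsf{e}\}=C^{i+3}.
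\]
Counting the letters $\theta$ shows that there is no other induced differential on the cohomology of $\{\pi,\,\cdot\,\}$. So $\gr\sF$ is quasi-isomorphic to the free algebra on the $t_{\mathsf{m},i}$ and $t'_{\mathsf{m},i}$ with $dt_{\mathsf{m},i+3}=v^2t'_{\mathsf{m},i}$. This is $v^2$ times a de Rham differential. Its homology is the sum of
\[
	\sF_0=\CC[t_{\mathsf{m},i}:i\leq2]
\]
and of classes with $\deg_v\leq1$.

Take $\tau=\nu(u_i)=\frac15$, $\nu(\theta_i)=\frac45$ and $\nu(z)=1$. The hairs cost $24g/5$, the generator $v$ costs $-\frac45$, and $w$ costs $-\frac25$. All the other $t_{\mathsf{m},i}$ and $t'_{\mathsf{m},i}$ without legs, and the elements of $\fq_1'$, cost at least $0$. Since $k+W/5\leq16g/5+O(1)$, a relevant monomial satisfies
\[
	4\deg_v+2\deg_w\geq8g-O(1).
\]
With no letter $z$, this gives $\deg_v>g$; with $2g+2$ letters $z$, it gives $\deg_v>1$. The same holds in the adjacent degrees. Now the potentials $\pi+\sum_{i\leq2}t_{\mathsf{m},i}\mathsf{m}C^i$ are zeros of $d_0$, so the restriction to them is a chain map $\mathrm{ev}\colon\sF\to\sF_0$. In both cases, we conclude that it is injective on the relevant part of $H(\sF)$.

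\noindent\textbf{Step 4:} Set all the generators of $\sF_0$ involving $z$, except $w$, to zero. Then $T$ becomes a non-zero multiple of $w^2\partial_v$. Its $(g+1)$-st power is injective on polynomials divisible by $v^{g+1}$, which excludes the kernel.

For the cokernel, take $\tau=\nu(u_i)=-1$, $\nu(\theta_i)=2$ and $\nu(z)=1$. The monomials of $\sF_0$, the hairs in question, the elements of $\fq'_1$ and $\det\fq'_1$ all contribute even numbers to the cost, while $\varepsilon$ costs $-1$. Hence $k-W$ would be odd.\qed

\begin{theorem}\label{thm:survive}
For large $g$, the cycles $x$ in Theorem \ref{thm:cycle} are not boundaries in $\sA$.
\end{theorem}
\noindent Proof. Suppose $x=dy$. The degree of $y$ is at most $3$, and its number of edges, $16g-6$ or $16g-2$, is even.

Let $p\leq2$ and assume $y\in\sA_{p+1,p}$, which is automatic for $p=0$. Since $x\in\sA_{8,8}$, the element $y$ defines a class in $\LG_{\tilde G}(X(\CC^{p+1|p}))$ by \eqref{eq:schur}. This class vanishes by Lemma \ref{lem:strata} (1), and so does its image in $H(\sA/\sA_{p+2,p+1})$. After subtracting a boundary, we have $y\in\sA_{p+2,p+1}$. We thus arrive at $y\in\sA_{4,3}$.

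Now $y$ defines a class in $\LG_{\tilde G}(X(\CC^{4|3}))$. The restriction to $\CC^{3|3}$, given by (D2) and by setting $z$ and $z^*$ to zero, commutes with inverting $\Phi$. By Lemmata \ref{lem:sl2} and \ref{lem:strata} (2), the restricted class is zero, and so is its image in $H(\sA/\sA_{4,4})$. We may therefore assume $y\in\sA_{4,4}$.

We return to $U=\CC^{8|8}$ and the stabiliser $Q$ of $\xi$, and claim that $S_\lambda(U)$ is a projective $Q$-module if $\lambda_4\geq4$. The functor $\mathrm{DS}_A$ of Appendix \ref{sec:proj} commutes with Schur functors. By Lemma \ref{lem:proj}, it suffices to show that $\dim\mathrm{DS}_A\,\mathfrak{psq}(3)\leq(3|3)$ for each non-zero $A\in\mathfrak{gl}_3$ with $A^2$ semisimple. Here $A$ acts on the even part by the commutator, and on the odd part by the anticommutator modulo scalars.
\begin{itemize}
	\item If $A^2$ is not scalar, its kernel has dimension $(2|2)$ or $(4|4)$. In the latter case, the centraliser of $A^2$ is $\mathfrak{gl}_2\oplus\mathfrak{gl}_1$. If $A$ acted on the kernel by zero, the commutators would force $A=\mathrm{diag}(a,a,c)$ and the anticommutators $a=c=0$.
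	\item If $A^2$ is scalar, we need the rank of $A$ to be at least $5$. It is $8$ for scalar $A$. Otherwise it is at least $4$ on the even part, and it is non-zero on the odd part, which generates $\mathfrak{psq}(3)$.
\end{itemize}
This proves the claim. By (D1) and (D2), the map in Theorem \ref{thm:cycle} now factors on homology through
\[
	\sA_{4,4}\to X_{4,4}(U)^Q\simeq\LG_Q(X_{4,4}(U))\to\LG_Q(X(U)|_\xi).
\]
It kills $x=dy$, which is a contradiction.\qed

\section{The Johnson Homomorphism and Associators}\label{sec:result}

\subsection{Minimal Models}

For $c\geq0$, let $L_c$ be the minimal model of the Quillen construction of the coalgebra $\sC(F_{2g+c})$, and let $L_\infty\simeq\mathfrak{G}_g$ be that of $\sC(F)$. These are obtained $\Sp$-equivariantly by homotopy transfer, which converges because the weights are positive. They are free graded Lie algebras whose generators of degree $k-1$ are the reduced homology $H_k$ of the coalgebra, and whose differential $\partial$ is decomposable. The inclusions of coalgebras induce morphisms $L_c\to L_{c'}$ whose linear parts are the maps on homology. We call composites of these \textit{standard}.

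The generators of weight $1$ are $\Lambda^3H$, in degree $0$. Let $\mathbb{T}$ be the free Lie algebra on them, which standard morphisms preserve.

\begin{lemma}\label{lem:model}
Let $\kappa\in\{0,1\}$ and $c\geq0$. For large $g$, there is a standard morphism $\phi\colon L_c\to L_\infty$ with the following property: every element of degree $<\kappa$ which is a Lie polynomial in generators of weight $<16g-2\kappa$ is sent into $\mathbb{T}$.
\end{lemma}
\noindent Proof. Call a generator \textit{low} if its degree is $<\kappa$. A monomial of degree $<\kappa$ either contains a generator of negative degree or consists of low generators, and $\mathbb{T}$ is zero in negative degrees. Hence, if a morphism sends the low generators of weight $\leq W$ into $\mathbb{T}$, it does so for all the polynomials of degree $<\kappa$ in generators of weight $\leq W$.

Let $P(r,i)$ be the following statement: for each $c$, there is $c'$ such that, for large $g$, some standard morphism $L_c\to L_{c'}$ sends the low generators of weight $\leq2gr+i$ into $\mathbb{T}$. Put $i_0=-2\kappa-1$; we need $P(8,i_0)$. By Lemma \ref{lem:cluster}, $P(1,i_0)$ holds, and $P(r,i)$ for all $i$ implies $P(r+1,i_0)$.

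It remains to deduce $P(r,i)$ from $P(r,i-1)$ for $r\leq7$. We compose three morphisms. The first is given by $P(r,i-1)$. In its target, the low generators of weight $2gr+i$ have bounded $|\mu|$ and $|k|$ by Lemma \ref{lem:cluster}. By Theorem \ref{thm:vanish}, Lemma \ref{lem:legs} and \eqref{eq:interleave}, a second morphism makes them decomposable. A third one, given again by $P(r,i-1)$, sends the decomposable elements of this weight and of degree $<\kappa$ into $\mathbb{T}$.\qed

\subsection{Main Results}

\begin{theorem}\label{thm:johnson}
For all sufficiently large $g$, the kernel of $\tau_g\colon\gr\mathcal{I}_{g,1}\to\mathfrak{h}_g$ in degree $16g-3$ contains a copy of $H$. So does the kernel of the Johnson homomorphism of the closed surface.
\end{theorem}
\noindent Proof. By Theorems \ref{thm:cycle} and \ref{thm:survive}, Lemma \ref{lem:legs} and \eqref{eq:interleave}, there is $c$ such that, for large $g$, the generators of $L_c$ of degree $1$ and weight $16g-3$ contain a copy of $H$ which injects into the generators of $L_\infty$. Let $x\neq0$ be in this copy, and take $\phi$ from Lemma \ref{lem:model} with $\kappa=1$. Since $\partial x$ is decomposable, the element $\varrho=\partial\phi(x)$ lies in $\mathbb{T}$. It is a boundary, so it maps to zero in $\mathfrak{h}_g$.

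Let $\mathfrak{r}$ be the ideal of $\mathbb{T}$ generated by the kernel of $\mathbb{T}\to\mathfrak{h}_g$ in weight $2$. By Lemma \ref{lem:connected}, this kernel consists of boundaries in $L_\infty$. If $\varrho\in\mathfrak{r}$, we thus have $\varrho=\partial y$ with $y$ decomposable. Then $\phi(x)-y$ is a cycle of degree $1$ with a non-zero linear part, so it is not a boundary. This contradicts $H_1(\mathfrak{G}_g)=0$. Hence the kernel of $\mathbb{T}/\mathfrak{r}\to\mathfrak{h}_g$ contains $H$ in weight $16g-3$.

By Hain's theorem \cite{hain}, $\gr\mathcal{I}_{g,1}$ is generated by $\Lambda^3H$ with only quadratic relations for $g\geq6$. So $\tau_g$ factors through a surjection onto $\mathbb{T}/\mathfrak{r}$, and the first claim follows.

In degrees $>2$, the kernel of the map from $\gr\mathcal{I}_{g,1}$ to its closed analogue is $\gr\pi_1(\Sigma)$ \cite{hain}. This Lie algebra is centre-free and acts on itself by inner derivations, so it meets $\ker\tau_g$ trivially. This proves the second claim.\qed

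\begin{remark}
By the stable injectivity \cite{nw}, these elements vanish in $\gr\mathcal{I}_{g',1}$ for large $g'$. Thus, although $\mathcal{I}_{g,1}$ is a subgroup of $\mathcal{I}_{g',1}$, the induced map of Malcev completions is not injective.
\end{remark}

\begin{lemma}\label{lem:exotic}
For large $g$, there is $D\in\mathfrak{h}_g$ of degree $16g$ which is not in $\mathfrak{m}_g$, but lies in $\mathfrak{m}_{g'}$ for $g'>48g$.
\end{lemma}
\noindent Proof. As above, some $L_c$ has a generator $x$ of degree $0$ and weight $16g$ with a non-zero image among the generators of $L_\infty$. Lemma \ref{lem:model} with $\kappa=0$ gives $\partial\phi(x)=0$. The boundaries and the elements of $\mathbb{T}$ of this weight are decomposable, so the class $D\in H_0(\mathfrak{G}_g)\subset\mathfrak{h}_g$ of $\phi(x)$ is not in $\mathfrak{m}_g$. In genus $g'>3W$, Lemma \ref{lem:kostant} only allows $J=\varnothing$ in weight $W$, so the generators of weight $W$ have degree $W-1$. Therefore $H_0(\mathfrak{G}_{g'})=\mathfrak{m}_{g'}$ in weights $\leq16g$.\qed\\

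We recall the notation of \cite{gonzalez,taniguchi}. The Lie algebra $\mathfrak{t}^f_{g,n}$ is generated by copies $H_1,\dotsc,H_n$ of $H$ and by $t_{ij}=t_{ji}$. Its relations are the infinitesimal braid relations, the centrality of the $t_{ii}$, and
\[
	[h_i,h'_j]=\langle h,h'\rangle t_{ij},\qquad[h_i+h_j,t_{ij}]=[h_l,t_{ij}]=0,\qquad\omega_i+\sum_{j\neq i}t_{ij}=(g-1)t_{ii}
\]
for distinct $i,j,l$, where $\omega\in\mathbb{L}(H)$ is the symplectic element. The groups $\exp(\hat{\mathfrak{t}}^f_{g,n})$ form an operad module over framed chord diagrams. A Gonzalez--Drinfeld associator is an isomorphism to it from the completed module of framed parenthesised braids on $\Sigma$, lying over an accompanying Drinfeld associator.

\begin{theorem}\label{thm:assoc}
Let $g$ be sufficiently large and $D$ as in Lemma \ref{lem:exotic}. The formulae $h_i\mapsto D(h)_i$ and $t_{ij}\mapsto0$ define derivations of the $\mathfrak{t}^f_{g,n}$. For any genus $g$ Gonzalez--Drinfeld associator $Z$, the composite $e^D\circ Z$ is again one, has the same accompanying Drinfeld associator, and is not in the Zariski closure of $Z\cdot\Gamma_{g,1}$.
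\end{theorem}
\noindent Proof. Let $\mathfrak{p}_g$ be generated by $H_1$, $H_2$ and $t$ with the relations $[h_1,h_2']=\langle h,h'\rangle t$ and $[h_1+h_2,t]=0$. For $a\in\mathbb{L}(H)$, denote by $a_{12}$ its value on the elements $h_1+h_2$. Consider the equations
\begin{align}\label{eq:two}
	[D(h)_1,h'_2]+[h_1,D(h')_2]=0,\qquad D(h)_{12}=D(h)_1+D(h)_2.
\end{align}
For the derivation $h\mapsto\sum_\mathrm{cyc}\langle h,a\rangle[b,c]$ of degree $1$, the first one holds, since the coefficient of $[b_1,t]$ in it is
\[
	\langle h,a\rangle(\langle c,h'\rangle+\langle h',c\rangle)-\langle h,c\rangle(\langle a,h'\rangle+\langle h',a\rangle)=0.
\]
The second one holds up to a multiple of $t$. So these derivations act on $\mathfrak{p}_g$ and kill $t$. As $t$ commutes with every $a_{12}$, their iterated brackets satisfy \eqref{eq:two} exactly. This applies to our $D$ in genus $g'$. Since $\mathfrak{p}_g=\mathbb{L}(H_2\oplus\CC t)\rtimes\mathbb{L}(H_1)$ embeds into $\mathfrak{p}_{g'}$, the equations \eqref{eq:two} hold in genus $g$.

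Together with $D(\omega)=0$, they show that $D$ respects the relations of $\mathfrak{t}^f_{g,n}$ and commutes with the doubling of strands. It clearly commutes with deletions and permutations, and it kills the $t_{ij}$. Hence $e^D\circ Z$ is an associator over the same Drinfeld associator.

Suppose that it is in the Zariski closure of $Z\cdot\Gamma_{g,1}$. Forget the framings on two strands and take the kernel of the deletion of the first strand. On the side of braids, this is the Malcev Lie algebra of the once-punctured surface \cite{hain}. The associator $Z$ identifies it with the completion of $\mathbb{L}(H_2)$, on which $D$ acts in the given way. The Zariski closure of $\Gamma_{g,1}$ in the automorphism group of this Lie algebra has the associated graded Lie algebra $\mathfrak{sp}(H)\oplus\mathfrak{m}_g$ \cite{hain,survey}. It follows that $D\in\mathfrak{m}_g$, which is a contradiction.\qed

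\appendix
\section{A Projectivity Criterion}\label{sec:proj}

The odd part of $\mathfrak{pq}(3)$ is $\mathfrak{gl}_3$. If $A\in\mathfrak{gl}_3$ has a semisimple square, the Duflo--Serganova functor $\mathrm{DS}_AV$ is the homology of $A$ on the kernel of $A^2$ in $V$. It is a symmetric monoidal functor. We prove the case that we need of the general criterion proposed in \cite[Section 10]{ghss}.

\begin{lemma}\label{lem:proj}
A finite-dimensional $PQ(3)$-module $V$ with $\mathrm{DS}_AV=0$ for all such $A\neq0$ is projective.
\end{lemma}
\noindent Proof. By Serganova--Sherman \cite[Theorem 1.1 and Section 3]{ss}, the image $K$ of $Q(2)\times Q(1)$ is a splitting subgroup of $PQ(3)$, so projectivity can be checked on $K$. We have $\mathfrak{k}_1=\mathfrak{gl}_2\oplus\mathfrak{gl}_1$. For a finite-dimensional $K$-module $V'$, the groups $\Ext^*_K(V',V)$ are computed by
\[
	\mathsf{E}(V',V)=(\Hom(V',V)\otimes\CC[\mathfrak{k}_1])^{K_0},
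\]
whose differential at $A\in\mathfrak{k}_1$ is the action of $A$. It is linear over $\CC[\mathfrak{k}_1]^{K_0}=\CC[p_1,p_2,p_3]$.

Let $A\neq0$ be a semisimple matrix in $\mathfrak{k}_1$. Its orbit is closed and its stabiliser is reductive. Since $\mathrm{DS}_A\End V=0$, we have $\mathrm{id}_V=[A,y]$ with $y$ invariant under the stabiliser. Extend $y$ to an element of $\mathsf{E}(V,V)$. The determinant of $dy$ is an invariant polynomial which is non-zero at $A$, and it is a coboundary by the Cayley--Hamilton theorem. By the Nullstellensatz, some powers $p_i^N$ are coboundaries in $\mathsf{E}(V,V)$. They are therefore null-homotopic on every $\mathsf{E}(V',V)$, linearly over $\CC[p_1,p_2,p_3]$.

The $p_i$ form a regular sequence defining the nilpotent cone $\mathcal{N}$ of $\mathfrak{gl}_2$, on which $A^2=0$. The complex $\Hom(V',V)\otimes\CC[\mathcal{N}]$ is exact away from the origin, and the local cohomology of $\CC[\mathcal{N}]$ at the origin lies in negative degrees. So this complex is exact in degrees $\geq2$. Hence the Koszul complex of the $p_i$ on $\mathsf{E}(V',V)$, and then that of the $p_i^N$, is exact above a degree independent of $V'$. The latter contains $\mathsf{E}(V',V)$ as a direct summand. Thus $V$ has a finite injective dimension. Since injectives and projectives coincide, $V$ is projective.\qed

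\end{document}
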